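\documentclass[12pt]{article}
\usepackage{amsthm, amsmath, amssymb, enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CDD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}
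\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ach}{\widehat{\mathrm{ch}}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Str}{\mathrm{Tr}_s}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\db}{\bar\partial}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sN}{\mathsf{N}}

\begin{document}
\title{Arithmetic Chern Numbers of Gauss--Manin Bundles\\ with Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

We compute arithmetic Chern numbers of the relative de Rham cohomology of an arbitrary smooth projective family, with coefficients in a definite eigenbundle of an abelian scheme. The answer is a combination of logarithmic derivatives of Artin $L$-functions at a negative integer, as conjectured by Maillot--R\"ossler \cite{MR1, MR2}. The Artin characters need not be abelian or rational-valued, and there is no restriction on the Hodge numbers of the cohomology. Our starting point is Yuan's formula \cite{Yu} for the modular height of a Shimura curve, which fits the same conjecture.

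Below we give the statement, place it among the known results, and outline the argument.

\subsection{Chern numbers of the Gauss--Manin bundle}\label{sec statement}

Let $E$ be a CM field of discriminant $d_E$, with Galois closure $\wt E\subset\CC$, and put $G=\Gal(\wt E/\QQ)$. Let $K\subset\CC$ be a number field containing $\wt E$, and let $k\geq2$ be an integer. Fix the following data:
\begin{enumerate}[(1)]
\item a smooth projective variety $X$ over $K$ of dimension $k-1$;
\item a smooth projective morphism $f:Y\to X$ of relative dimension $n$, with relative tangent bundle $T_f$;
\item a polarized abelian scheme $A$ over $Y$ with an action of $O_E$.
\end{enumerate}
The action decomposes $H^1_{\rm dR}(A/Y)$ into flat bundles $V_\sigma$ of a common rank $r$, indexed by $\sigma\in\Hom(E,K)$. Let $\omega_\sigma\subset V_\sigma$ be the Hodge subbundle. The \emph{Gauss--Manin bundles with coefficients} are
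$$
H^l_\sigma=R^lf_*(\Omega^\bullet_{Y/X}\otimes V_\sigma).
$$
Their sum over $\sigma$ is the summand of $H^{l+1}_{\rm dR}(A/X)$ on which multiplication by $2$ on $A$ acts with eigenvalue $2$. Write $\gr^jH^l_\sigma$ for the graded pieces of the Hodge filtration, and put
$$
\mu(\sigma)=\sum_{l,j}(-1)^l\,j\,\deg\ch_{k-1}(\gr^jH^l_\sigma)\in\QQ .
$$

Fix an embedding $\tau$ which is \emph{definite}, meaning that $\omega_\tau=V_\tau$. The Hodge metric of $V_\tau$ is then flat. The bundles $H^l_\tau$ are in general far from unitary: their graded pieces are $R^bf_*(\Omega^a_{Y/X}\otimes V_\tau)$ with $a+b=l$.

Choose a nonzero multiple $N$ of $d_E$ such that the data extend to $f:\CY\to\CX$ and $\CA$ over $O_K[1/N]$, with the same smoothness and projectivity, and such that the sheaves
$$
\CH^{a,b}_\tau=R^bf_*(\Omega^a_{\CY/\CX}\otimes\CV_\tau)
$$
are locally free. Here $\CV_\tau$ is the $\tau$-part of $H^1_{\rm dR}(\CA/\CY)$. A conjugation-invariant K\"ahler metric on $\CY(\CC)$ gives these sheaves $L^2$-metrics. Arithmetic degrees over $O_K[1/N]$ take values in $\RR/\sum_{p\mid N}\QQ\log p$, and we write $\equiv$ for equality there.

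Let $u:\Hom(E,K)\to\QQ$ satisfy $u(\bar\sigma)=(-1)^ku(\sigma)$. In the manner of Colmez \cite{Co}, we form the class function
$$
u^\natural(g)=\frac1{|G|}\sum_{h\in G}u(hg^{-1}h^{-1}\tau)=\sum_\chi m_\chi\,\chi(g).
$$
The irreducible characters $\chi$ that occur have parity $(-1)^k$, so $L(s,\chi)$ is finite and nonzero at $s=1-k$. Define
$$
\mathbf L_k(u)=\sum_\chi m_\chi\left(\frac{L'(1-k,\chi)}{L(1-k,\chi)}+\frac{\chi(1)}2\Big(1+\frac12+\cdots+\frac1{k-1}\Big)\right).
$$
The function $\mu$ has the required parity by Lemma \ref{griffiths}.

\begin{thm}[Chern number]\label{main}
For every definite embedding $\tau$,
$$
\sum_{a,b}(-1)^{a+b}\,\adeg\ach_k(\ol\CH{}^{a,b}_\tau)\equiv-\mathbf L_k(\mu).
$$
\end{thm}

This is not the whole conjecture of Maillot and R\"ossler. We obtain an equality of numbers rather than of classes in the arithmetic Chow group, and we do not determine the rational multiples of $\log p$ for $p\mid N$. We do not treat indefinite $\tau$, or the degree $k=1$. A single group $H^l_\tau$ is isolated only when the others are known, for instance when they vanish.

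\subsection{Shimura curves and related formulas}

Let $F\neq\QQ$ be the totally real subfield of $E$, and assume for simplicity that $F/\QQ$ is Galois. Let $C$ be a connected Shimura curve of small level, attached to a hermitian plane over $E$ which is indefinite at exactly one place $\sigma_0$ of $F$. It is commensurable with components of curves studied in \cite{Yu}. Its universal abelian scheme has $r=2$. The degree of $\omega_\sigma$ is $\frac12\deg K_C$ if $\sigma$ lies above $\sigma_0$, and is $0$ otherwise.

The Kodaira--Parshin construction gives non-isotrivial smooth families $Y\to X$ of curves of arbitrarily large genus $\gamma$ over a projective curve, with a map $Y\to C$ that is surjective on every fiber. The monodromy of $V_\sigma$ on a fiber is irreducible, so only $H^1_\sigma$ is nonzero. For definite $\tau$, the Hodge numbers of $H^1_\tau$ are $(2\gamma-2,2\gamma-2)$. Theorem \ref{main} and Lemma \ref{griffiths} give
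\begin{multline*}
\adeg\ach_2(\ol\CH{}^{1,0}_\tau\oplus\ol\CH{}^{0,1}_\tau)
\equiv-\frac{K_{Y/X}^2}{6}\left(\frac{\zeta'(-1)}{\zeta(-1)}+\frac12\right)\\
-\frac{K_{Y/X}\cdot K_C}{2[F:\QQ]}\sum_\chi\chi(\sigma_0\tau^{-1})\frac{L'(-1,\chi)}{L(-1,\chi)} .
\end{multline*}
Here $\chi$ runs over the irreducible characters of $\Gal(F/\QQ)$. For $\tau|_F=\sigma_0$, the last sum would be $\zeta_F'(-1)/\zeta_F(-1)$, which is the main term of Yuan's formula. The remaining embeddings separate the individual Artin factors of $\zeta_F$.

The closest earlier result is the theorem of Maillot--R\"ossler \cite[\S7]{MR2}. It treats the cohomology with constant coefficients of a smooth projective family with an action of a finite cyclic group, and it produces Dirichlet $L$-functions. See also K\"ohler \cite{Ko} for abelian schemes. Characters induced from trivial or quadratic characters of totally real fields occur in the averaged Colmez formula \cite{AGHM, YZ} and in the modular heights computed by Yuan \cite{Yu}, Bruinier--Howard \cite{BH} and Guo \cite{Gu}. Those characters are rational-valued. Over function fields, Feng--Yun--Zhang \cite{FYZ} obtain general Artin $L$-functions from volumes of moduli of shtukas.

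\subsection{Idea of proof}

\subsubsection*{The direct image}
The first step moves the problem from $X$ to $Y$. Recall the additive class of Gillet--Soul\'e,
$$
R(T_f)=\sum_{m\geq1\ \rm odd}\left(2\zeta'(-m)+\zeta(-m)\Big(1+\frac12+\cdots+\frac1m\Big)\right)\ch_m(T_f).
$$

\begin{thm}[Gauss--Bonnet with coefficients]\label{GB}
Let $f:\CY\to\CX$ be as above. Let $\ol\CV$ be any hermitian bundle of rank $r$ on $\CY$ with flat Chern connection, such that the sheaves $\CH^{a,b}=R^bf_*(\Omega^a_{\CY/\CX}\otimes\CV)$ are locally free. Then
$$
\sum_{a,b}(-1)^{a+b}\,\adeg\ach_k(\ol\CH{}^{a,b})
\equiv\adeg\big(\hat c_n(\ol T_f)\,\ach_k(\ol\CV)\big)-\frac r2\deg\big(c_n(T_f)R(T_f)\big).
$$
\end{thm}

As in \cite{MR2}, we apply arithmetic Riemann--Roch to the de Rham complex, and the issue is the analytic torsion form. For constant coefficients it vanishes by a theorem of Bismut \cite{Bi}, proved by comparing holomorphic and de Rham superconnections. In \S\ref{sec torsion} we follow his idea and give a short proof of the integrated statement with unitary coefficients.

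\subsubsection*{The coefficient bundle}
The second step evaluates $\ach_k(\ol\CV_\tau)$ on cycles. The bundle is flat at the archimedean places, but its reduction modulo $p$ is destabilized by Frobenius. In \S\ref{sec lattices} we change its lattice along the inverse Frobenius twists of the prismatic Dieudonn\'e module. The $m$-th change alters the Chern number by the term of $p^m$ in the Dirichlet series of $L'/L$ at $s=k$. This is an analogue in degree $k$ of the local computation of Colmez \cite{Co}, and Frobenius plays a similar role in \cite{FYZ}.

After making the changes with $p^m\leq M$, the bundle is nef on all fibers up to a twist of size $1/M$. A theta function argument in \S\ref{sec theta}, in the spirit of the slope estimates of Bost \cite{Bo}, bounds its heights from below after the same twist. Its Chern number is then $O(M^{-1}\log M)$. This imitates the vanishing of Chern classes of numerically flat bundles due to Demailly--Peternell--Schneider \cite{DPS}.

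\subsubsection*{The comparison}
Geometric Riemann--Roch splits $\mu$ into two parts. One depends on $\sigma$ and matches the second step. The other is constant in $\sigma$ and matches the class $R$.

\subsection{Notations and conventions}

\begin{enumerate}[(1)]
\item Artin $L$-functions are defined with the arithmetic Frobenius and have no gamma factors. The logarithmic derivative is extended linearly to class functions.
\item Geometric degrees are taken over $K$. Arithmetic degrees are divided by the degree of the ground field over $\QQ$. Thus a top form $\alpha$ on $\CX(\CC)$ has arithmetic degree $\frac1{2[K:\QQ]}\int\alpha$.
\item $\PP(W)$ parametrizes the rank one quotients of $W$. Tensor products of line bundles are often written additively.
\item Brackets of operators are supercommutators, and $\ii=\sqrt{-1}$.
\end{enumerate}

\section{Analytic torsion forms}\label{sec torsion}

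This section proves Theorem \ref{GB}. Until \S\ref{sec proof GB}, $f:Y\to X$ is a holomorphic submersion of compact complex manifolds, with fibers $Z$ of dimension $n$ and with $m=\dim X\geq1$. Fix a K\"ahler form $\eta$ on $Y$ and a unitary flat bundle $V$ on $Y$. The sheaves $R^bf_*(\Omega^a_{Y/X}\otimes V)$ are locally free, by the Hodge decomposition and semicontinuity.

\subsection{Review of the torsion form}

The orthogonal complement of $TZ$ gives horizontal lifts $U^H$ of vector fields $U$ on $X$, and a splitting $\eta=\eta_Z+\eta_H$ into vertical and horizontal parts. Let $T(U_1,U_2)$ be minus the vertical part of $[U_1^H,U_2^H]$.

Let $\mathbf E$ be the infinite-dimensional bundle on $X$ whose fiber is the space of all smooth $V$-valued forms on $Z$. Write $\mathsf a$ and $\mathsf b$ for the operators that multiply an $(a,b)$-form by $a$ and by $b$. Supertraces refer to the parity of $a+b$. The Chern connections of $TZ$ and $V$, applied along horizontal lifts, define a connection $\nabla$ on $\mathbf E$. The symbols $d,\partial,\db$ denote the fiberwise operators.

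Bismut's superconnection and the number operator are, for $t>0$,
$$
B_t=\nabla+\sqrt t\,(\db+\db^*)+\frac1{2\sqrt t}\big(\iota_{T^{0,1}}-\iota_{T^{0,1}}^*\big),
\qquad
\sN_t=\mathsf b-\frac{\ii\eta_H}t .
$$
Here $\iota$ is contraction, and the adjoint is taken after evaluating $T$ on two real tangent vectors of $X$. These are the operators of \cite{BiGS, BK} for the bundles $\Omega^a_{Y/X}\otimes V$, summed over $a$. The K\"ahler form of those papers is $-\eta$.

The form
$$
\alpha_t=\Str\big(\sN_t\exp(-B_t^2)\big)
$$
has an asymptotic expansion as $t\to0$ and a limit $\alpha_\infty$ as $t\to\infty$. Put
$$
\zeta_1(s)=-\frac1{\Gamma(s)}\int_0^1(\alpha_t-\alpha_\infty)\,t^{s-1}dt,\qquad
\zeta_2(s)=-\frac1{\Gamma(s)}\int_1^\infty(\alpha_t-\alpha_\infty)\,t^{s-1}dt,
$$
both continued to $s=0$. Let $\mathbf T(V)$ be the alternating sum over $a$ of the torsion forms of $\Omega^a_{Y/X}\otimes V$. By the definition in \cite{BK}, it equals $\zeta_1'(0)+\zeta_2'(0)$ up to a constant factor in each degree.

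\begin{prop}\label{vanishing}
We have $\int_X\mathbf T(V)=0$.
\end{prop}

\subsection{Two flat superconnections}

Let $\sL$ be multiplication by $\eta_Z$, let $\Lambda$ be its adjoint, and put $\sH=[\sL,\Lambda]=\mathsf a+\mathsf b-n$. These operators generate an action of $\mathrm{SL}_2(\CC)$ on $\mathbf E$ which commutes with $\nabla$ and $\eta_H$.

\begin{lem}\label{two flat}
For each $t>0$ there are superconnections $A_1,A_2$ on $\mathbf E$ with
$$
A_1^2=A_2^2=0,\qquad A_1+A_2=2B_t,\qquad [A_1,S_1]=[A_2,S_2]=0,
$$
where
$$
S_1=t(\ii\sH+\sL+\Lambda)+\eta_H,\qquad S_2=t(\ii\sH-\sL-\Lambda)+\eta_H .
$$
\end{lem}

\begin{proof}
\emph{Step 1. The total differential.}
The horizontal splitting turns the de Rham differential of $(Y,V)$ into a superconnection of square zero. By \cite[\S3]{BiL}, it is the sum of $d$, the Lie derivative along horizontal lifts, and $\iota_T$. Write it as
$$
D=\nabla+\kappa+d+\iota_T .
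$$
Since $\eta$ is closed, the Chern connection of $TZ$ is the vertical Levi-Civita connection, and its torsion has type $(1,1)$; see \cite[Theorem 1.7]{BiGS}. Hence $\kappa(U)$ is the derivation induced by a conjugate-linear endomorphism of the real tangent bundle of $Z$. So $\kappa$ has bidegrees $(1,-1)$ and $(-1,1)$ on the fibers.

The operator $D$ commutes with multiplication by $\eta$, which is $\sL+\eta_H$. The parts of this relation of degrees one and two on $X$ are
$$
[\kappa,\sL]=0,\qquad[\sL,\iota_T]=[d,\eta_H].
$$
As $\kappa$ commutes with $\sL$ and $\sH$, it commutes with $\mathrm{SL}_2(\CC)$. Put $\delta=[\Lambda,d]$. Apply $[\Lambda,\cdot]$ to the second relation, and use $[\Lambda,\iota_T]=0$ and $[\sH,\iota_T]=-\iota_T$. This gives $\iota_T=[\delta,\eta_H]$, so
$$
D=\nabla+\kappa+d+[\delta,\eta_H].
$$
The K\"ahler identities hold with unitary flat coefficients and give $\delta=\ii(\db^*-\partial^*)$. Comparing bidegrees, $\iota_{T^{0,1}}=\ii[\db^*,\eta_H]$, whose adjoint is $\ii[\db,\eta_H]$. Therefore
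\begin{equation}\label{Bt}
B_t=\nabla+\sqrt t\,(\db+\db^*)+\frac{\ii}{2\sqrt t}[\db^*-\db,\eta_H].
\end{equation}

\medskip
\noindent\emph{Step 2. The Weil operator.}
Conjugating $D$ by $\ii^{\mathsf a-\mathsf b}$, we get another superconnection of square zero commuting with $\sL+\eta_H$:
$$
D'=\nabla-\kappa+d'+[\delta',\eta_H],\qquad d'=\ii(\partial-\db),\quad\delta'=[\Lambda,d']=-\db^*-\partial^* .
$$

\medskip
\noindent\emph{Step 3. The Lefschetz action.}
We have $[\sL,d]=[\Lambda,\delta]=0$ and $[\sL,\delta]=d$. Thus $d$ and $\delta$ span a standard representation of $\mathrm{SL}_2(\CC)$, and so do $d'$ and $\delta'$. If $xw-yz=1$, conjugation by a suitable element of the group sends
$$
d\mapsto xd+y\delta,\qquad\delta\mapsto zd+w\delta,\qquad\sL\mapsto x^2\sL-y^2\Lambda-xy\sH,
$$
and acts in the same way on $d',\delta'$. Let $A_1$ and $A_2$ be the conjugates of $D$ and $D'$ for the respective choices
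$$
(x,y,z,w)=\Big(\sqrt t,\,-\ii\sqrt t,\,\frac{-\ii}{2\sqrt t},\,\frac1{2\sqrt t}\Big),\qquad
\Big(\ii\sqrt t,\,-\sqrt t,\,\frac1{2\sqrt t},\,\frac{-\ii}{2\sqrt t}\Big).
$$
The conjugates of $\sL+\eta_H$ are then $S_1$ and $S_2$. Finally,
$$
A_1+A_2=2\nabla+\sqrt t\,(d+\ii d'-\ii\delta-\delta')+\frac1{2\sqrt t}[\delta-\ii\delta'-\ii d+d',\,\eta_H].
$$
Since $d+\ii d'=2\db$ and $\delta-\ii\delta'=2\ii\db^*$, this is twice \eqref{Bt}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanishing}]
Put $S(t)=S_1+S_2=2\ii t\,\sH+2\eta_H$, so that
\begin{equation}\label{number}
\sN_t=\frac{S(t)}{2\ii t}+(n-\mathsf a).
\end{equation}
For $s,t>0$, consider
$$
I(s,t)=\int_X\Str\big(S(t)\exp(-sB_t^2)\big).
$$

We claim that $I(s,t)$ does not depend on $s$. The difference $A_2-A_1$ is a fiberwise operator, and $[A_1,A_2-A_1]=4B_t^2$. Moreover $A_1$ commutes with $B_t^2$ and with $S_1$. Hence
$$
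4S_1B_t^2\exp(-sB_t^2)=\big[A_1,\ S_1(A_2-A_1)\exp(-sB_t^2)\big].
$$
The supertrace of the bracket of a superconnection with a family of smoothing operators is an exact form; see \cite[\S9.3]{BGV}. The same argument applies with the indices exchanged, and the claim follows from Stokes' theorem.

Let $\psi_s$ multiply $j$-forms on $X$ by $s^{j/2}$. Then
$$
\psi_sB_{st}^2\psi_s^{-1}=sB_t^2,\qquad\psi_sS(st)\psi_s^{-1}=sS(t).
$$
It follows that $I(s,t)=s^{m-1}I(1,st)$. By the claim, $I(1,t)=t^{1-m}I(1,1)$.

The form $\Str((n-\mathsf a)\exp(-B_t^2))$ is a combination of Chern character forms of superconnections, so its integral is independent of $t$. By \eqref{number}, there are constants $c_0,c_1$ with
$$
\int_X\alpha_t=c_0+c_1t^{-m}.
$$
Since $m\geq1$, we have $\int_X\alpha_\infty=c_0$. Thus
$$
\int_X\zeta_1(s)=-\frac{c_1}{\Gamma(s)(s-m)}=-\int_X\zeta_2(s).
$$
This proves the proposition.
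\end{proof}

\subsection{The Gauss--Bonnet formula}\label{sec proof GB}

Return to the setting of Theorem \ref{GB}. For a hermitian bundle $\ol\xi$ on $\CY$ with locally free direct images, the arithmetic Riemann--Roch theorem states that
$$
\sum_b(-1)^b\ach(\ol{R^bf_*\xi})-\mathbf a\big(\text{torsion form of }\ol\xi\,\big)
=f_*\Big(\wh\Td(\ol T_f)\big(1-\mathbf a(R(T_f))\big)\ach(\ol\xi)\Big),
$$
where $\mathbf a$ sends a form to its class in the arithmetic Chow group. This is \cite[Theorem 3.2]{GRS}, with the description of the direct image of a non-acyclic bundle that follows from \cite{Ma}; it is used in this form in \cite{MR2}.

Take $\ol\xi=\ol\Omega{}^a_{\CY/\CX}\otimes\ol\CV$ and form the alternating sum over $a$. The Borel--Serre identity gives
$$
\wh\Td(\ol T_f)\sum_a(-1)^a\ach(\ol\Omega{}^a_{\CY/\CX})=\hat c_n(\ol T_f),
$$
and the Chern character form of $\ol\CV$ is the constant $r$. Now take the arithmetic degree of the part of codimension $k$. The torsion forms contribute zero by Proposition \ref{vanishing}. This proves Theorem \ref{GB}.

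\section{Quotients of the Hodge bundle}\label{sec theta}

Here we bound from below the degrees of quotients of the Hodge bundle. Let $\CZ$ be a regular projective flat scheme over $O_K$. Let $\CA$ be an abelian scheme of relative dimension $g$ over $\CZ$, with a polarization on the generic fiber. Denote by $\ol\omega$ its bundle of invariant one-forms with the Hodge metric. For an algebraic point $z$, put $h^+(z)=\max\{0,\adeg z^*\ol\omega\}$.

\begin{prop}\label{slope}
There is a constant $C$ such that, for every algebraic point $z$, every rank one quotient $\ol Q$ of $z^*\ol\omega$ over a number field, and every $M\geq2$,
$$
\adeg\ol Q\geq-\frac4Mh^+(z)-C\log M .
$$
\end{prop}

\begin{proof}
It suffices to treat large $M$.

\medskip
\noindent\emph{Step 1. Theta series.}
Let $\Gamma$ be the lattice $E_8$. Take orthogonal roots $e_1,e_2$ and put $e=e_1+\ii e_2$, so that $(e,e)=0$. For $\Omega$ in the Siegel upper half space and $w\in(\Gamma\otimes\CC)^g$, set
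$$
\Theta(\Omega,w)=\sum_{x\in\Gamma^g}\exp\Big(\pi\ii\sum_{i,j}(x_i,x_j)\Omega_{ij}+2\pi\ii\sum_j(x_j,w_j)\Big).
$$
For $v\in\CC^g$, expand
$$
\Phi(t)=\Theta(\Omega,t\,e\otimes v)=\sum_{m\geq0}\theta_m(\Omega)(v)\frac{(2\pi\ii t)^m}{m!}.
$$
The Gram matrix of $e\otimes v$ is zero, so the exponential factor in the transformation law of $\Theta$ under $\mathrm{Sp}_{2g}(\ZZ)$ disappears. Hence $\theta_m$ is a Siegel modular form of level one and weight $\mathrm{Sym}^m\otimes\det^4$. Its Fourier coefficients are finite sums of the polynomials $(\sum_j(x_j,e)v_j)^m$, which have coefficients in $\ZZ[\ii]$. By the $q$-expansion principle \cite[V.1]{FC}, $\theta_m$ is a section of $\mathrm{Sym}^m\omega\otimes(\det\omega)^4$ on the moduli stack of principally polarized abelian varieties over $\ZZ[\ii]$. On a fixed compact set of complex moduli, Cauchy's inequality bounds its norm by $C_0^m\,m!$ for $m\geq1$.

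\medskip
\noindent\emph{Step 2. Non-vanishing.}
Let $\mathcal K$ be a compact set of matrices $\Omega$ on which $\Theta(\Omega,0)\neq0$. We claim that there is a constant $J$ with the following property. For all large $M$, all $\Omega\in\mathcal K$ and all $v\neq0$, we have $\theta_m(\Omega)(v)\neq0$ for some $m$ with $M<m<22J^2M$.

The function
$$
\|\Theta\|(\Omega,w)=|\Theta(\Omega,w)|\exp\Big(-\pi\sum_{i,j}(\mathrm{Im}\,w_i,\mathrm{Im}\,w_j)\big((\mathrm{Im}\,\Omega)^{-1}\big)_{ij}\Big)
$$
is invariant under the period lattice. In real coordinates it is a continuous function on $\mathcal K\times(\RR/\ZZ)^{16g}$, positive on $\mathcal K\times\{0\}$. Scale $v$ so that $2\pi\,{}^t\bar v(\mathrm{Im}\,\Omega)^{-1}v=1$. Then
$$
|\Phi(t)|=\|\Theta\|(\Omega,t\,e\otimes v)\exp(|t|^2)\leq C_1\exp(|t|^2).
$$
By the box principle on the torus, there are constants $J$ and $c_1>0$, depending only on $\mathcal K$, such that
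\begin{equation}\label{large}
|\Phi(t)|\geq c_1\exp(t^2)\quad\text{for some }t=j\sqrt M,\ 1\leq j\leq J.
\end{equation}
By Cauchy's inequality on the circle of radius $\sqrt{m/2}$, the $m$-th term of the series of $\Phi(t)$ is at most $C_1(2\mathrm e\,t^2/m)^{m/2}$ in absolute value, where $\mathrm e=\exp(1)$. For $m\leq t^2$ this is at most $C_1(2\mathrm e)^{t^2/2}$. For $m\geq22t^2$ it is at most $C_12^{-m}$. Since $\sqrt{2\mathrm e}<\mathrm e$, these terms cannot account for \eqref{large} when $M$ is large. The claim follows.

\medskip
\noindent\emph{Step 3. The product formula.}
Near a point of $\CZ(\CC)$, a rational symplectic basis of homology gives period matrices $\Omega$. Since $\Theta(j\Omega,0)\to1$ as $j\to\infty$, we may multiply them by an integer and assume $\Theta(\Omega,0)\neq0$.

By compactness of $\CZ(\CC)$, every fiber $\CA_z$ therefore has an isogeny of bounded degree to a principally polarized $A'$ which, at one complex place, has a period matrix in a fixed set $\mathcal K$ as in Step 2. The isogeny respects the polarizations up to a scalar from a fixed finite set. Consequently all conjugates of $A'$ lie in a fixed compact subset of the moduli space. Also $A'$ has good reduction everywhere, and replacing $\CA_z$ by $A'$ changes $\adeg\ol Q$ and $h^+(z)$ by bounded amounts.

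At the chosen place, $Q$ corresponds to a line $\CC v$ in the Lie algebra of $A'$. Take $m$ as in Step 2. The image of $\theta_m(A')$ in $Q^m\otimes(\det\omega_{A'})^4$ is a nonzero integral section, of norm at most $C_0^m\,m!$ at every archimedean place. Hence
$$
m\,\adeg\ol Q+4\,\adeg\ol\omega_{A'}\geq-m\log(C_0m).
$$
Dividing by $m$ gives the result.
\end{proof}

\section{Lattices at the finite places}\label{sec lattices}

We now construct integral models of $V_\tau$ which are almost nef on the special fibers, and compute their Chern numbers.

\subsection{The setting}\label{sec setting}

In this section and the next, $\CZ$ is a regular integral scheme of dimension $k\geq2$, projective and flat over $O_K$. It carries an abelian scheme $\CA$ with an $O_E$-action, polarized on the generic fiber, for which $\tau$ is definite. We assume that the quotient $V_\tau$ of the generic fiber of $\omega$ extends to a locally free quotient $\CV$ of $\omega$. Over $O_K[1/d_E]$ we have eigenbundles $\omega_\sigma\subset\CV_\sigma$, and $\CV=\CV_\tau$ there. Put
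$$
u(\sigma)=\deg\big(\ch_{k-1}(\omega_\sigma)|_{\CZ_K}\big).
$$
As a smooth complex bundle, $\omega_{\bar\sigma}$ is conjugate to $V_\sigma/\omega_\sigma$, and $V_\sigma$ is flat. So in cohomology
\begin{equation}\label{parity}
\ch_{k-1}(\omega_{\bar\sigma})=(-1)^k\ch_{k-1}(\omega_\sigma),\qquad\ch_{k-1}(\omega_\tau)=0 .
\end{equation}

Fix an ample hermitian line bundle $\ol\CB$ on $\CZ$ with positive curvature, such that $H^1_{\rm dR}(\CA/\CZ)\otimes\CB$ is globally generated and $h_{\ol\CB}\geq4h^+$.

A \emph{cover} is a projective surjection from a normal integral scheme to $\CZ$ which is finite on the generic fiber. A \emph{lattice} is a vector bundle $\CW$ on a cover, with generic fiber the pull-back of $V_\tau$. We give it the flat metric. Its Chern numbers are computed on a regular alteration \cite{dJ} and divided by the degree of that alteration over $\CZ$. We suppress pull-backs from the notation. We say that $\CW$ is \emph{$\epsilon$-nef at $p$} if $\CO(1)+\epsilon\CB$ is nef on the fiber of $\PP(\CW)$ above $p$.

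We use the following facts on localized Chern characters; see \cite[\S\S1--2]{GS} and \cite[\S18.1]{Fu}. For lattices $\CW'\subset\CW$, the class $\ach(\ol\CW)-\ach(\ol\CW{}')$ is represented by the localized Chern character of the complex $\CW'\to\CW$. This is a vertical cycle with rational coefficients, and its part above $p$ depends only on the inclusion near that fiber. If $\CW/\CW'$ is a vector bundle $\CG$ on an effective Cartier divisor $\CDD$ with trivial normal bundle, then
\begin{equation}\label{localized}
\adeg\ach_k(\ol\CW)-\adeg\ach_k(\ol\CW{}')=\adeg\big(\ch_{k-1}(\CG)\cap[\CDD]\big).
\end{equation}

\subsection{Unramified primes}

\begin{prop}\label{unramified}
Let $p\nmid d_E$, and let $F_p\in G$ be a Frobenius element. For every $m\geq0$ there is a lattice $\CE_m$, with $\CE_0=\CV$, such that:
\begin{enumerate}[(1)]
\item $\CV\subset\CE_m\subset p^{-1/(p-1)}\CV$;
\item $\CE_m$ is $p^{-m-1}$-nef at $p$;
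\item $\displaystyle\adeg\ach_k(\ol\CE_m)=\adeg\ach_k(\ol\CV)+\sum_{j=1}^m\frac{u^\natural(F_p^{-j})}{p^{jk}}\log p$.
\end{enumerate}
\end{prop}

\begin{proof}
We work at one place $v\mid p$ of $K$ at a time. Let $F_v\in G$ be its Frobenius element. Fix a compatible system $p^\flat=(p^{1/p^j})_j$ of roots of $p$.

\medskip
\noindent\emph{Step 1. Dieudonn\'e modules.}
Let $\CZ^+$ be the normalization of $\CZ$ in an algebraic closure of its function field. Let $R$ be the $v$-adic completion of the ring of functions of $\CZ^+$ over an affine open subset of $\CZ$. It is $p$-torsion free, and the $p$-th power map $R/p^{1/p}\to R/p$ is bijective. So $R$ is perfectoid by \cite[Lemma 3.10]{BMS}. Put $\BA=W(R^\flat)$, with Frobenius $\varphi$. The kernel of Fontaine's map $\vartheta:\BA\to R$ is generated by $\xi=p-[p^\flat]$.

Let $\fM$ be the first prismatic cohomology of $\CA_R$ over $(\BA,\xi)$. We use $\xi$ to trivialize the Breuil--Kisin twist modulo $\xi$. By \cite{BS} and \cite[\S4.5]{AL}, $\fM$ is finite projective, functorial and compatible with base change, and it has the following properties:
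\begin{enumerate}[(a)]
\item $\varphi^*\fM\otimes_\vartheta R=H^1_{\rm dR}(\CA_R/R)$;
\item there is an exact sequence $0\to H^1(\CA_R,\CO)\to\fM\otimes_\vartheta R\to\omega_R\to0$;
\item the Frobenius map $\varphi^*\fM\to\fM$ is injective with cokernel $\omega_R$.
\end{enumerate}
The completion of $O_{\wt E}$ at $v$ is unramified over $\ZZ_p$, so its map to $R$ lifts uniquely to $\BA$. Hence $\fM=\bigoplus_\sigma\fM_\sigma$ under $O_E$, and (c) splits into exact sequences
\begin{equation}\label{frobenius}
0\longrightarrow\varphi^*\fM_\sigma\longrightarrow\fM_{F_v\sigma}\longrightarrow\omega_{F_v\sigma,R}\longrightarrow0 .
\end{equation}

\medskip
\noindent\emph{Step 2. The chain of modules.}
Put $\vartheta_j=\vartheta\circ\varphi^{-j}$, and define finite projective $R$-modules
$$
E_j=\fM_{F_v^j\tau}\otimes_{\BA,\vartheta_j}R .
$$
Since $\tau$ is definite, (b) gives $E_0=\CV_R$. For $j\geq1$, the element $\vartheta_j(\xi)=p-p^{1/p^j}$ is a unit multiple of $p^{1/p^j}$. Tensoring \eqref{frobenius} along $\vartheta_j$ therefore gives an injection $E_{j-1}\to E_j$. Its cokernel is
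$$
G_j=\omega_{F_v^j\tau,R}\otimes_RR/p^{1/p^j},
$$
where the map $R\to R/p\to R/p^{1/p^j}$ is the inverse of the $p^j$-th power map. So $G_j$ is finite projective over $R/p^{1/p^j}$. Writing $\Fr$ for the absolute Frobenius, and using (a) for the second isomorphism, we have
\begin{equation}\label{twists}
(\Fr^j)^*G_j\simeq\omega_{F_v^j\tau}\otimes R/p^{1/p^j},\qquad
(\Fr^{j+1})^*(E_j/p)\simeq\CV_{F_v^{j+1}\tau}\otimes R/p .
\end{equation}
The second isomorphism also holds for $j=0$.

\medskip
\noindent\emph{Step 3. Descent.}
Since $\sum_{j\geq1}p^{-j}=1/(p-1)$, we have $\CV_R\subset E_j\subset p^{-1/(p-1)}\CV_R$. The construction is compatible with shrinking the affine open set. By Beauville--Laszlo gluing \cite{BL}, the modules $E_j$ for all $v\mid p$ define vector bundles $\CE_j$ on $\CZ^+$, equal to $\CV$ away from $p$.

The scheme $\CZ^+$ is the limit of the finite covers of $\CZ$ that it dominates. For $j\leq m$, the bundles, inclusions, cokernels and isomorphisms \eqref{twists} are data of finite presentation, so they descend to one finite cover. They persist on further covers and alterations. This gives (1). Part (2) follows from \eqref{twists}, because $\CV_\sigma\otimes\CB$ is globally generated.

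\medskip
\noindent\emph{Step 4. The Chern number.}
Apply \eqref{localized} to $\CE_{j-1}\subset\CE_j$, with $\CDD=\mathrm{div}(p^{1/p^j})$. The cycle $[\CDD]$ is $p^{-j}$ times the fiber above $p$. Frobenius pull-back multiplies $\ch_{k-1}$ by $p^{k-1}$, and Chern numbers are constant in flat families. So the place $v$ contributes
$$
p^{-j}\cdot p^{-j(k-1)}\cdot u(F_v^j\tau)\cdot\frac{[K_v:\QQ_p]}{[K:\QQ]}\log p .
$$
The sum over $v\mid p$ averages $F_v$ over its conjugacy class. This gives (3).
\end{proof}

\subsection{Ramified primes}

At the remaining primes we use the modified Hodge bundle of Pilloni--Stroh \cite{PS}.

\begin{prop}\label{ramified}
For any prime $p$, there is a lattice $\CE$ with $p^2\CV\subset\CE\subset\CV$ which is $0$-nef at $p$.
\end{prop}

\begin{proof}
Pass to a finite cover over whose generic fiber the Cartier dual of $\CA[p^3]$ is constant. By normality, its points extend to homomorphisms $\CA[p^3]\to\mathbb G_m$. Pulling back the invariant form of $\mathbb G_m$ gives global sections of $\omega/p^3\omega$, and hence of $\CV/p^3\CV$. Let $\CE\subset\CV$ be the preimage of the subsheaf that they generate. After a normalized blow-up centered above $p$, we may assume that $\CE$ is locally free.

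The cokernel of the Hodge--Tate map of a $p$-divisible group over $O_{\CC_p}$ is killed by $p^2$; see \cite{Fa} and \cite[\S1]{PS}. So $p^2\CV\subset\CE$ holds at every $\ol\ZZ_p$-point, and by normality it holds everywhere. In particular $p^3\CV\subset p\CE$. Our sections thus define global sections of $\CE/p\CE$ which generate it.
\end{proof}

\section{Chern numbers of the coefficient bundle}

We combine \S\ref{sec theta} and \S\ref{sec lattices} to evaluate $\ach_k(\ol\CV_\tau)$ on arithmetic cycles.

\subsection{Passing to the limit}

Keep the setting of \S\ref{sec setting}. For $M\geq2$, define a lattice $\CW_M$ on a common cover as follows. Above $p\mid d_E$, it is the lattice of Proposition \ref{ramified}. Above $p\nmid d_E$, it is $\CE_m$, where $m$ is the largest integer with $p^m\leq M$. It differs from $\CV$ at finitely many primes, and it is $M^{-1}$-nef at every prime.

\begin{lem}\label{limit}
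We have $\adeg\ach_k(\ol\CW_M)=O(M^{-1}\log M)$.
\end{lem}

\begin{proof}
Fix $j$ with $1\leq j\leq k$. Let $\ol\CL$ and $\ol\CL_M$ be the tautological hermitian line bundles on $\PP(\CV^{\oplus j})$ and $\PP(\CW_M^{\oplus j})$. The generic fibers have dimension $\nu=jr+k-2$. Denote by $L$ and $B$ the generic fibers of $\CL$ and $\CB$. The curvature of $L$ is locally pulled back from $\PP^{jr-1}$. So $L$ is nef, and $L^\nu=0$ because $k\geq2$.

By the inclusions in Propositions \ref{unramified} and \ref{ramified},
$$
|h_{\ol\CL_M}-h_{\ol\CL}|\leq2\log|d_E|+\sum_{p\leq M}\frac{\log p}{p-1}=O(\log M).
$$
Let $M^{-1}\leq t\leq\nu+2$. Then $\ol\CL_M+t\ol\CB$ is ample on the generic fiber and nef on all fibers, and its curvature is semipositive. Its heights are at least $-O(\log M)$, by Proposition \ref{slope} for $\CA^j$. They are at most $O(\log M)$ above a fixed Zariski dense set of points of bounded height in $\PP(V_\tau^{\oplus j})$. Such a set is given by the preimages of the points with root of unity coordinates under a finite map to $\PP^\nu$.

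Let $P_M(t)=(\ol\CL_M+t\ol\CB)^{\nu+1}$ be the normalized arithmetic self-intersection number. By Zhang's theorem on successive minima \cite[Theorem 5.2]{Zh}, the ratio of $P_M(t)$ to $(\nu+1)(L+tB)^\nu$ lies between the infimum and the essential minimum of the height. Hence
$$
|P_M(t)|\leq C\,(L+tB)^\nu\log M,
$$
with $C$ independent of $M$ and $t$. Interpolating at $t=1,\dots,\nu+2$, all coefficients of the polynomial $P_M$ are $O(\log M)$. Since $L^\nu=0$, we also have $P_M(1/M)=O(M^{-1}\log M)$. Therefore
$$
\ol\CL_M^{\,\nu+1}=P_M(0)=O(M^{-1}\log M).
$$

By Mourougane \cite{Mo}, the direct image of $\hat c_1(\ol\CL_M)^{\nu+1}$ is the $k$-th Segre polynomial in the arithmetic Chern classes, up to a polynomial of degree $k-1$ in the Chern forms. The latter vanishes for a flat metric. By Newton's identities, $P_M(0)$ is thus the arithmetic degree of the part of codimension $k$ of
$$
\exp\Big(j\sum_{i\geq1}(i-1)!\,\ach_i(\ol\CW_M)\Big).
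$$
This is a polynomial in $j$ of degree at most $k$, with no constant term, and with linear coefficient $(k-1)!\,\adeg\ach_k(\ol\CW_M)$. Its values at $j=1,\dots,k$ are $O(M^{-1}\log M)$, and so are its coefficients.
\end{proof}

\begin{prop}\label{coefficient}
We have $\adeg\ach_k(\ol\CV)+\mathbf L_k(u)\in\sum_{p\mid d_E}\QQ\log p$.
\end{prop}

\begin{proof}
Put $\phi(g)=u^\natural(g^{-1})$. By Proposition \ref{unramified}(3),
$$
\adeg\ach_k(\ol\CW_M)=\adeg\ach_k(\ol\CV)+\rho+\sum_{p\nmid d_E}\ \sum_{j\geq1,\ p^j\leq M}\frac{\phi(F_p^j)}{p^{jk}}\log p .
$$
Here $\rho\in\sum_{p\mid d_E}\QQ\log p$ comes from the ramified primes and is independent of $M$. Let $M\to\infty$. The series converges absolutely, and the left side tends to zero by Lemma \ref{limit}. Since $\phi$ has rational values, the missing Euler factors contribute rational multiples of $\log p$. So modulo $\sum_{p\mid d_E}\QQ\log p$, the number $\adeg\ach_k(\ol\CV)$ equals $(L'/L)(k,\phi)$.

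For a character $\chi$ of parity $(-1)^k$ and conductor $\mathfrak f_\chi$, the functional equation gives
$$
\frac{L'(k,\bar\chi)}{L(k,\bar\chi)}+\frac{L'(1-k,\chi)}{L(1-k,\chi)}=-\log\mathfrak f_\chi+\chi(1)\,\gamma_k,
$$
where $\gamma_k$ depends only on $k$. Multiply by $m_\chi$ and sum. By \eqref{parity},
$$
\sum_\chi m_\chi\,\chi(1)=u(\tau)=0 .
$$
This removes both $\gamma_k$ and the harmonic sum in $\mathbf L_k(u)$. The coefficient of $\log p$ in $\sum m_\chi\log\mathfrak f_\chi$ is the pairing of $u^\natural$ with the Artin character at $p$. It is rational, and it vanishes for $p\nmid d_E$.
\end{proof}

\subsection{Arbitrary cycles}

Return to $\CY$ and $\CA$ over $O_K[1/N]$, as in \S\ref{sec statement}.

\begin{cor}\label{cycles}
Let $\hat\beta\in\wh{\mathrm{CH}}{}^n(\CY)$ have generic fiber $\beta$, and put $u_\beta(\sigma)=\deg(\beta\cdot\ch_{k-1}(\omega_\sigma))$. Then
$$
\adeg\big(\hat\beta\cdot\ach_k(\ol\CV_\tau)\big)\equiv-\mathbf L_k(u_\beta).
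$$
\end{cor}

\begin{proof}
The form $\ch_k(\ol\CV_\tau)$ is zero. So by \cite[\S2.3]{BoGS}, the left side is the height of a cycle underlying $\hat\beta$, and the Green current plays no role. We may therefore consider a single integral subscheme $\CZ_0\subset\CY$ of dimension $k$.

Suppose that $\CZ_0$ is vertical. The class $\ch_k(V_\tau)$ vanishes in the rational cohomology of $Y$. By smooth proper base change, it vanishes in the $\ell$-adic cohomology of every geometric fiber of $\CY$. Both sides are then zero.

Suppose that $\CZ_0$ is horizontal. By Gabber's lemma \cite{De} and de Jong's theorem \cite{dJ}, there is a regular $\CZ$, projective over $O_K$, with an alteration $\CZ[1/N]\to\CZ_0$, such that $\CA$ extends to a semi-abelian scheme over $\CZ$. The $O_E$-action extends by normality. We may also arrange that $V_\tau$ extends to a locally free quotient of $\omega$.

The extension is an abelian scheme. Otherwise some algebraic point $z$ would have a reduction with a nonzero toric part. That torus lifts to the Raynaud extension of $\CA_z$, and its rational cocharacter group is a nonzero $E$-vector space. Every embedding of $E$ would then occur in the Lie algebra of $\CA_z$. This contradicts $\omega_{\bar\tau}=0$.

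We are now in the setting of \S\ref{sec setting}. The result follows from Proposition \ref{coefficient} and the projection formula.
\end{proof}

\section{Comparison of the two sides}

It remains to compute $\mu$ and to match it with Theorem \ref{GB}.

\subsubsection*{The geometric side}

\begin{lem}\label{griffiths}
For every $\sigma$, we have $\mu(\sigma)=u_f(\sigma)+r\,b_f$, where
$$
u_f(\sigma)=\deg\big(c_n(T_f)\,\ch_{k-1}(\omega_\sigma)\big),\qquad
b_f=\zeta(1-k)\deg\big(c_n(T_f)\,\ch_{k-1}(T_f)\big).
$$
In particular $\mu(\bar\sigma)=(-1)^k\mu(\sigma)$.
\end{lem}

\begin{proof}
The Hodge spectral sequence of $\Omega^\bullet_{Y/X}\otimes V_\sigma$ degenerates by a theorem of Deligne; see \cite[\S2]{Zu}. The bundles $\Omega^a\otimes(V_\sigma/\omega_\sigma)$ and $\Omega^a\otimes\omega_\sigma$ lie in filtration degrees $a$ and $a+1$. Thus in $K_0(X)$,
$$
\sum_{l,j}(-1)^lj\,[\gr^jH^l_\sigma]=Rf_*\Big(\sum_a(-1)^a[\Omega^a_{Y/X}]\big(a[V_\sigma]+[\omega_\sigma]\big)\Big).
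$$
Apply Grothendieck--Riemann--Roch in cohomology, where $\ch(V_\sigma)=r$. If $x_1,\dots,x_n$ are the Chern roots of $T_f$, then
\begin{align*}
\Td(T_f)\sum_a(-1)^a\ch(\Omega^a_{Y/X})&=c_n(T_f),\\
\Td(T_f)\sum_a(-1)^aa\,\ch(\Omega^a_{Y/X})&=-x_1\cdots x_n\sum_{i=1}^n\frac1{\exp(x_i)-1}.
\end{align*}
For $k\geq2$, the coefficient of $x^{k-1}/(k-1)!$ in $-1/(\exp(x)-1)$ is $\zeta(1-k)$. Taking the part of degree $n+k-1$ gives the formula. The parity follows from \eqref{parity} and the vanishing of $\zeta(1-k)$ for odd $k\geq3$.
\end{proof}

\subsubsection*{The arithmetic side}

By Theorem \ref{GB}, the left side of Theorem \ref{main} is
$$
\adeg\big(\hat c_n(\ol T_f)\,\ach_k(\ol\CV_\tau)\big)-\frac r2\deg\big(c_n(T_f)R(T_f)\big).
$$
The first term is $-\mathbf L_k(u_f)$ by Corollary \ref{cycles}.

If $k$ is odd, then $R(T_f)$ has no part of degree $k-1$, and $b_f=0$. If $k$ is even, the second term equals
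$$
-r\,b_f\left(\frac{\zeta'(1-k)}{\zeta(1-k)}+\frac12\Big(1+\frac12+\cdots+\frac1{k-1}\Big)\right).
$$
In both cases the second term is $-\mathbf L_k$ of the constant function $r\,b_f$. By Lemma \ref{griffiths}, the two terms add up to $-\mathbf L_k(\mu)$. This completes the proof of Theorem \ref{main}.

\end{document}
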